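# $\mathbb E_3$-structures on quotients of $MU$, and Dwork congruences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strickland showed that a torsion-free regular quotient of an even $\mathbb E_\infty$-ring is homotopy commutative when its ideal is stable under one power operation. We show that this is the first of an infinite sequence of congruence conditions, defined at every prime, which are necessary for an $\mathbb E_2$-algebra structure. For polynomial quotients of $MU_{(p)*}$ they are also sufficient for an $\mathbb E_3$-algebra structure. As a consequence we classify the forms of $BP\langle n\rangle$ that are $\mathbb E_3$-algebras, answering a question of Hahn and Wilson.

## 1. Introduction

Fix a prime $p$ and put $Z=\mathbb Z_{(p)}$ and $k=MU_{(p)}$. Ideals and elements of graded rings are homogeneous. An $R_*$-algebra is *$\mathbb E_m$-realisable over $R$* if it is the homotopy ring of an $\mathbb E_m$-$R$-algebra.

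### Known results

Let $R$ be an even $\mathbb E_\infty$-ring.

* Strickland [S, Theorems 2.6, 2.7] realises a localised regular quotient of $R_*$ as a *homotopy commutative* $R$-ring if $2$ is invertible in it. He also does so if it has no $2$-torsion, its ideal $I$ has a regular sequence of generators of nonnegative degree, and $\widetilde P(I)\subset I+(2)$. Here $\widetilde P\colon R_d\to R_{2d+2}/2$ is a power operation. The homotopy products are classified in [JW].
* Regular quotients are $\mathbb E_1$-$R$-algebras [A], as are quotients by arbitrary sequences [HW1].
* $BP$ is an $\mathbb E_4$-ring retract of $k$ [BM2]. Quillen's map $MU\to BP$ is an $\mathbb E_2$-map [CM].
* *Some* form of $BP\langle n\rangle$ is an $\mathbb E_3$-$MU$-algebra [HW2]. The introduction of [HW2] asks which forms are $\mathbb E_3$-$BP$-algebras, citing Strickland's obstruction at $p=2$. Cranford [C] constructs $HZ$ and most $H\mathbb Z/p^n$ as $\mathbb E_3$-$k$-Thom spectra.

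### New results

In §5 we define *admissible sequences* $(x_0,x_1,\dots)$ in $R_*$, with $|x_i|+2=p^i(|x_0|+2)$. Call an ideal $I$ **closed** if every admissible sequence satisfies, for all $i\ge1$,
$$x_0,\dots,x_{i-1}\in I\quad\Longrightarrow\quad x_i\in I+(p^i).$$

**Theorem A.** *Let $R$ be a $p$-local even $\mathbb E_\infty$-ring.*

1. *Every element of $R_*$ begins an admissible sequence. If $p=2$ and $|x_0|\geq 0$, then $x_1\equiv\widetilde P(x_0)$ mod $(2,x_0)$. So the case $i=1$ of closedness is Strickland's condition.*
2. *For any family of admissible sequences $(x_{\alpha,i})_{i}$, the $R$-module $\bigotimes_{\alpha,i}R/x_{\alpha,i}$ is an $\mathbb E_3$-$R$-algebra. No regularity is needed.*
3. *If $R_*/I$ is torsion-free and $\mathbb E_2$-realisable over $R$, then $I$ is closed.*
4. *Suppose $I$ is generated by a regular sequence and $R_*/I$ is torsion-free. Then $I$ is closed if and only if there is an $\mathbb E_3$-$R$-algebra whose homotopy is a free $R_*/I$-module on a basis containing $1$.*

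Over $k$ the result is sharper. Let $F$ be the universal formal group law, $a_N=[\mathbb{CP}^{N-1}]$ and $v_1=a_p$. Over $\hat k_*=(v_1^{-1}k_*)^\wedge_p$, the law $F$ has height one. Put
$$h(t)=\prod_{c\in F[p]}(t+_Fc).$$
Let $\psi\colon\hat k_d\to\hat k_{pd}$ be the ring endomorphism for which $h$ is a homomorphism $F\to\psi F$. It lifts Frobenius. A **Dwork sequence** is a sequence $w_i\in\hat k_{p^id}$, $i\geq0$, such that
$$w_i\equiv\psi(w_{i-1})\pmod{p^{2i}}\qquad(i\ge1).$$

**Theorem B.** *Let $A_*=k_*/I$ be a polynomial $Z$-algebra on any number of generators of positive degree. The following are equivalent.*

* (a) *$A_*$ is $\mathbb E_2$-realisable over $k$.*
* (b) *$A_*$ is $\mathbb E_3$-realisable over $k$.*
* (c) *$I$ is closed.*

*In (a) and (b) one may replace $A_*$ by any localisation in which $p$ is not invertible. If $v_1\ne0$ in $A_*/p$, and $\hat I$ is the kernel of $\hat k_*\to\hat A_*=(v_1^{-1}A_*)^\wedge_p$, these conditions are also equivalent to:*

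* (d) *Every element of $\hat I$ begins a Dwork sequence contained in $\hat I$.*

**Corollary C.** *$BP$, with Quillen's orientation, is an $\mathbb E_3$-$MU$-algebra.*

By a *form of $BP\langle n\rangle$* we mean a graded ring retraction $f\colon BP_*\to Z[v_1,\dots,v_n]$. It makes the target a $BP_*$-algebra, and a $k_*$-algebra through Quillen's map.

**Corollary D.** *The following hold both for realisation over $k$ and for realisation over the $\mathbb E_4$-ring $BP$.*

1. *A form is $\mathbb E_2$-realisable if and only if it is $\mathbb E_3$-realisable. Such forms exist.*
2. *Let $f$ be realisable and $i\ge0$. Let $f'$ range over the realisable forms that agree with $f$ on $v_j$ for $j\le n+i$. Then $f'(v_{n+1+i})$ takes exactly the values congruent to $f(v_{n+1+i})$ modulo $p^i$.*
3. *A form that agrees with some realisable form in each finite range of degrees is realisable.*

**Corollary E.** *Over $k$:*

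1. *A form $f$ of $BP\langle1\rangle$ is $\mathbb E_3$-realisable if and only if the numbers $\rho_i=f(a_{p^{i+2}})f(a_{p^i})^p/f(a_{p^{i+1}})^{p+1}$ satisfy $\rho_i\equiv\rho_{i-1}$ mod $p^{2i+1}$ for all $i\geq1$.*
2. *At $p=2$, the Araki form of $BP\langle1\rangle$ satisfies Strickland's condition but is not $\mathbb E_2$-realisable.*
3. *For $p$ odd and $n\ge2$, the Hazewinkel forms of $BP\langle n\rangle$ and $E(n)$ are not $\mathbb E_2$-realisable, although they are homotopy commutative by [S].*

We make no claim about $\mathbb E_4$-structures. For a general regular quotient, the converse of A(3) is proved only in the form A(4).

The idea of forming quotients by base change from a polynomial algebra with even cells comes from the $\mathbb E_1$ case in [HW1]. Even $\mathbb E_4$-cells were exploited in [BM2, CM, C]. Our main new ingredients are a universal $\mathbb E_4$-algebra built from Witt vectors (§4), and an invariant that connects it to $\mathbb E_2$-algebras (§3) and to Rezk's logarithm (§7).

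## 2. Graded algebras

A *graded $\mathbb E_m$-algebra* $B$ is an $\mathbb N$-graded $\mathbb E_m$-$k$-algebra with $B_0=k$. We call this grading the *weight*. We write $B_{\le n}$ for the weight truncation, and $k\oplus M(n)$ for the trivial square-zero extension with $M$ in weight $n$. The map through the augmentation is denoted $0$. Everything in this section also applies over $Z$.

**Cells.** We use the standard theory of derived indecomposables $Q_m$ [BM1, GKR]. Maps $B\to k\oplus M(n)$ correspond to module maps $Q_m(B)_n\to M$. For $n>0$,
$$Q_m(B)_n\simeq\Sigma^{-m}(\operatorname{Bar}^mB)_n,$$
and the projection $B_n\to Q_m(B)_n$ is the iterated suspension $\sigma^m$. Suspension kills products.

The algebra $B$ is a colimit of algebras $B^{(n)}$ that agree with it in weights $\le n$. Here $B^{(0)}=k$, and $B^{(n)}$ is obtained by attaching $\mathbb E_m$-cells along the first map of a cofibre sequence
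$$\Sigma^{-1}Q_m(B)_n\to B^{(n-1)}_n\to B_n.\tag{1}$$
Say that $B$ has *even cells* if each $Q_m(B)_n$ is finite free on even generators. In that case, if $S$ has even homotopy, every map $B\to S_{\le n}$ lifts to $S$.

The main example is $Y=k[y]=k\otimes\Sigma^\infty_+\mathbb N$, with $y$ of weight $1$ and degree $0$. Its first two bar constructions are exterior and divided power algebras. So $Q_2(Y)_n=\Sigma^{2n-2}k$, and $Y$ has even $\mathbb E_2$-cells.

**Altering a map.** Among algebras concentrated in weights $\le n$, the product $S_{\le n}\times_k(k\oplus S_n(n))$ is also the coproduct. It therefore has a fold map to $S_{\le n}$. Given $\phi\colon B\to S_{\le n}$ and $a\colon Q_m(B)_n\to S_n$, folding defines an algebra map
$$\phi+a\colon B\to S_{\le n},$$
naturally in $S$. On underlying modules this adds $B_n\to Q_m(B)_n\xrightarrow{a}S_n$ to $\phi$.

The projection and the fold map identify the product above with $S_{\le n}\times_{S_{\le n-1}}S_{\le n}$. Hence every map to $S_{\leq n}$ that agrees with $\phi$ in weights $<n$ has the form $\phi+a$. Alterations in increasing weights converge, because $S=\lim S_{\le n}$.

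**Regrading.** For even $d$, the graded $\mathbb E_\infty$-structure on periodic bordism $MUP$ makes the functor $B\mapsto B(d)=\bigoplus_n\Sigma^{nd}B_n$ symmetric monoidal. Maps of $\mathbb E_m$-$k$-algebras $B(d)\to R$ correspond to graded maps $B\to R\langle d\rangle$, where $R\langle d\rangle_n=\Sigma^{-nd}R$ for $n>0$.

## 3. An invariant of $\mathbb E_2$-maps

For a graded $\mathbb E_2$-algebra $S$, let $G(S)$ be the fibre of $GL_1(\prod_nS_n)\to GL_1(k)$, and let $X(S)=B^2G(S)$. The underlying space of $G(S)$ is $\Omega^\infty\prod_{n>0}S_n$.

Since $X(Y)$ has even homotopy, the class $1+y\in\pi_2X(Y)$ extends to a map $\gamma\colon\mathbb{CP}^\infty\to X(Y)$. Fix such a map.

Now let $S$ be a graded $\mathbb E_3$-algebra, so that $X(S)$ is a loop space. Let $\phi\colon Y\to S$ be an $\mathbb E_2$-map and put $\beta=X(\phi)\gamma$. Using the multiplication of $\mathbb{CP}^\infty$, define
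$$\partial\beta\colon S^2\times\mathbb{CP}^\infty\to X(S),\qquad(v,z)\mapsto\beta(z)^{-1}\beta(vz).$$
This map is trivial on $*\times\mathbb{CP}^\infty$, so it gives a map $\mathbb{CP}^\infty\to\Omega^2X(S)=G(S)$. Equivalently, it gives a series of degree zero
$$U_\phi=1+\sum_{n>0}U_{\phi,n}(t),\qquad U_{\phi,n}(t)\in\pi_*S_n[[t]],\quad|t|=-2,$$
with $U_\phi(0)=1+\phi(y)$. Define
$$c_n(\phi)=\text{the coefficient of }t^{n-1}\text{ in }U_{\phi,n}\quad\in\pi_{2n-2}S_n.$$
These constructions are natural for $\mathbb E_3$-maps in $S$.

**Lemma 3.1.** *For $a\in\pi_{2n-2}S_n$ we have $c_n(\phi+a)=c_n(\phi)+\lambda_na$. Here $\lambda_n\in Z$ depends only on $n$ and is a unit multiple of $n$.*

*Proof.* The construction preserves products, and the fold map is an $\mathbb E_3$-map. So the formula holds with $\lambda_n=c_n(\kappa)$, where $\kappa\colon Y\to k\oplus\Sigma^{2n-2}k(n)$ is dual to the cell of weight $n$.

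We compute $\lambda_n$ after base change to $Z$. Then $X=K(Z,2n)$, and $\beta=bt^n$ for some $b\in Z$. Over $Z$, the map $\gamma$ is the double delooping of the ordinary homomorphism $\mathbb Z\to1+yZ[[y]]$ sending $1$ to $1+y$.

Suppose $p$ divides $b$. By adjunction, the augmented $\mathbb E_2$-algebra map
$$Z[\mathbb Z]\to Z[y]/y^{n+1}\xrightarrow{\kappa}Z\oplus\Sigma^{2n-2}\mathbb F_p$$
is then trivial. Restricting along $Z[y]\to Z[\mathbb Z]$, $y\mapsto[1]-1$, shows that $\kappa$ is trivial mod $p$, contrary to its definition. So $b$ is a unit.

Finally, $\partial\beta=b((t+v)^n-t^n)=bn\,vt^{n-1}$ in $H^*(S^2\times\mathbb{CP}^\infty)$, where $v$ now denotes the generator of $H^2(S^2)$. ∎

The invariant is not defined for $\mathbb E_2$-targets. The next lemma substitutes for naturality in that case.

**Lemma 3.2.** *Let $R$ be an $\mathbb E_\infty$-$k$-algebra and $A$ an $\mathbb E_2$-$R$-algebra with unit $\eta$. Let $\phi\colon Y\to R\langle d\rangle_{\le n}$ be an $\mathbb E_2$-map with $\eta\phi\simeq0$. Then $\eta_*c_n(\phi)=0$.*

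*Proof.* Put $R'=\bigoplus_{j=0}^n\Sigma^{-jd}R$ and $A'=R'\otimes_RA$. Since $A'$ is an $\mathbb E_2$-$R'$-algebra, it is a module over $R'$ in the symmetric monoidal category of $\mathbb E_2$-rings. This is compatible with projection to weight zero.

Apply $GL_1$, take fibres, and deloop twice. We obtain an action of $X_R=X(R\langle d\rangle_{\le n})$ on $X_A=X(A\langle d\rangle_{\le n})$, and $X(\eta)$ is the orbit map of the base point. For any space $W$, the classes in $[W,X_R]$ that become null in $X_A$ therefore form a subgroup, namely a stabiliser.

By hypothesis $\beta$ becomes null in $X_A$. Hence so does $\partial\beta$. The map
$$[\Sigma^2\mathbb{CP}^\infty_+,X_A]\to[S^2\times\mathbb{CP}^\infty,X_A]$$
has trivial kernel by the Puppe sequence, since $\mathbb{CP}^\infty$ is a retract of the product. Thus $\eta_*U_\phi=1$. ∎

## 4. The universal $\mathbb E_4$-algebra

**Proposition 4.1.** *There are a graded $\mathbb E_4$-algebra $T$ with even cells and an $\mathbb E_2$-map $\iota\colon Y\to T$ such that the elements $x_i=c_{p^i}(\iota)$ have the following properties.*

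1. *$\pi_*T=k_*[x_0,x_1,\dots]$.*
2. *The image of $x_i$ in $\pi_*Q_4(T)_{p^i}$ is $p^i$ times a basis element.*

*Proof.* **Step 1: construction over $Z$.** Let $H=Z[e_0,e_1,\dots]$ be the Hopf algebra of the additive group of $p$-typical Witt vectors. Give $e_i$ weight $p^i$ and homotopy degree $2p^i$. The graded dual of $H$ is also polynomial on generators of weights $p^i$ [Hu, RW]. The primitives of $H$ have as a basis the ghost polynomials
$$\mathrm{gh}_i=\sum_{j\le i}p^je_j^{p^{i-j}}.$$

Since weight $n$ is free and concentrated in degree $2n$, we may regard $H$ as a commutative cogroup in graded $\mathbb E_\infty$-$Z$-algebras. For any such cogroup $C$, let $\Omega C=\operatorname{Tot}C^{\otimes\bullet}$ be the cobar construction. This totalisation is finite in each weight. So $\Omega$ preserves tensor products, and $\Omega C$ is again a commutative cogroup. The natural map of cogroups $\operatorname{Bar}\Omega C\to C$ is an equivalence, by bar–cobar duality for connected graded coalgebras. Put $\bar T=\Omega^2H$, so that $\operatorname{Bar}^2\bar T=H$.

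Because the dual of $H$ is polynomial, $\pi_*\Omega H$ is exterior on classes of weight $p^i$ and degree $2p^i-1$. These are primitive for degree reasons. The next cobar spectral sequence is therefore polynomial on even classes, and it collapses. Hence
$$\pi_*\bar T=Z[\bar x_0,\bar x_1,\dots],$$
with $\bar x_i$ of weight $p^i$ and degree $2p^i-2$. Suspension is the edge map identifying $\operatorname{Cotor}^1$ with the primitives. So we may choose the generators with $\sigma^2\bar x_i=\mathrm{gh}_i$.

The bar spectral sequences show that $\operatorname{Bar}^4\bar T=\operatorname{Bar}^2H$ is free, with basis indexed by the divided-power monomials in the classes $\sigma^2e_j$. Thus $\bar T$ has even $\mathbb E_4$-cells. In weight $p^i$ there is a single cell of lowest degree, namely $\sigma^2e_i$, and
$$\sigma^4\bar x_i=\sigma^2\mathrm{gh}_i=p^i\sigma^2e_i.\tag{2}$$

**Step 2: lifting to $k$.** We construct $\mathbb E_4$-$k$-algebras $T^{(n)}$ with even cells such that
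$$Z\otimes_kT^{(n)}\simeq\bar T^{(n)},\qquad T^{(n)}_{\mathbb Q}\simeq k_{\mathbb Q}\otimes_{\mathbb Q}\bar T^{(n)}_{\mathbb Q}.$$
After composing with an automorphism, we can always arrange that the second equivalence reduces to the first.

Given $T^{(n-1)}$, put $M=T^{(n-1)}_n$ and $\bar M=Z\otimes_kM$. By (1), the even homotopy of $\bar M$ is torsion-free, and the attaching map $\bar\alpha\colon\Sigma^{-1}Q_4(\bar T)_n\to\bar M$ is onto the odd homotopy.

The Postnikov filtration of $k$ gives a convergent spectral sequence
$$k_*\otimes_Z\pi_*\bar M\Rightarrow\pi_*M.$$
It degenerates rationally, since $M_{\mathbb Q}$ is free. We claim that all differentials from odd to even total degree vanish. If this holds on earlier pages, the even part of the current page is a subgroup of the initial even part, so it is torsion-free. A differential into it is rationally zero, hence zero. This proves the claim.

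So every odd class of $\bar M$ lifts to $M$, and $\bar\alpha$ lifts to a map $\alpha\colon\Sigma^{-1}C\to M$ with $C$ even and free. Attach cells along $\alpha$ to define $T^{(n)}$.

Rationally, $1\otimes\bar\alpha$ is onto the odd homotopy and agrees with $\alpha$ modulo $k_{>0}$. Therefore $\alpha=(1\otimes\bar\alpha)(1+\nu)$ for an endomorphism $\nu$ of $C_{\mathbb Q}$ with entries in $k_{>0}\otimes\mathbb Q$. Since $1+\nu$ is invertible, the two rational cell attachments are equivalent. This completes the induction.

Let $T$ be the colimit. Each $T_n$ is connective with even free reduction, so it is even and free. Any lifts $x_i'$ of the $\bar x_i$ are then polynomial generators of $\pi_*T$. They satisfy property 2 by (2), because they lie in the lowest degree of $Q_4(T)_{p^i}$.

**Step 3: the generators.** Choose an $\mathbb E_2$-map $\iota$ with $\iota(y)=x_0'$. Put $n=p^i$, and let $\kappa\colon T\to k\oplus\Sigma^{2n-2}k(n)$ be the $\mathbb E_4$-map dual to the lowest cell. Then $\kappa\iota=0+a$ for some $a\in Z$. We claim that $a$ is a unit.

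Base change to $Z$ and apply $\operatorname{Bar}^2$. The coalgebra $\pi_*\operatorname{Bar}^2Z[y]$ has a basis $y^{[m]}$ with $\Delta y^{[m]}=\sum_j y^{[j]}\otimes y^{[m-j]}$, and $\iota$ induces a coalgebra map to $H$. Modulo $p$, the $i$-th iterate of the Verschiebung sends $\iota_*y^{[n]}$ to $\iota_*y^{[1]}=e_0\neq0$. It kills decomposables of weight $p^i$. So $\iota_*y^{[n]}$ is a unit multiple of $e_i$ modulo decomposables.

The map $\operatorname{Bar}^2\kappa$ kills decomposables and sends $e_i$ to a generator, as one sees by applying $\sigma^2$. This proves the claim.

By Lemma 3.1, $\kappa(x_i)=c_n(\kappa\iota)$ is a unit multiple of $p^i$. So is $\kappa(x_i')$, and $\kappa$ kills products. Hence $x_i$ is a unit multiple of $x_i'$ modulo decomposables. Both properties follow. ∎

## 5. Proof of Theorem A

If $R$ is an even $\mathbb E_\infty$-$k$-algebra, an **admissible sequence** is the image of $(x_0,x_1,\dots)$ under a graded $\mathbb E_4$-map $g\colon T\to R\langle d\rangle$, for some even $d$. We use the same letters $x_i$ for the images.

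A general $p$-local even $\mathbb E_\infty$-ring $R$ receives an $\mathbb E_4$-map from $MU$, since $B^4BU$ has even free homology [CM, §1]. Fix one. It gives an $\mathbb E_4$-map $R\otimes MU\to R$ that is onto in homotopy. We define the admissible sequences of $R$ to be the images of those of $R\otimes MU$.

Extension of scalars along this map is $\mathbb E_3$-monoidal, and restriction is lax $\mathbb E_3$-monoidal. So the constructions below push forward from $R\otimes MU$, and closedness may be checked on the preimage of the ideal. We may therefore work over an $\mathbb E_\infty$-$k$-algebra.

**Lemma 5.1.** *Every element begins an admissible sequence. One may add any multiple of $p^i$ to the term $x_i$, keeping the earlier terms and changing the later ones. If $I$ is closed, every element of $I$ begins an admissible sequence contained in $I$.*

*Proof.* Alter $g$ in weight $p^i$ using Proposition 4.1(2), and then extend over the remaining even cells. The case $g=0$, $i=0$ gives the first assertion. For the last, move $x_1,x_2,\dots$ into $I$ in turn and pass to the limit. ∎

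**Part (1).** It remains to compare $x_1$ with $\widetilde P$. That operation is defined using $S^2_+\wedge_{C_2}S^{2d}$, so it is natural for $\mathbb E_3$-maps. Changing the Thom class in its definition changes $\widetilde P(x)$ by a multiple of $x^2$. Modulo $x$ it is therefore compatible with regrading.

In $T$, weight and degree force $\widetilde P(x_0)=\mu x_1+\nu x_0^2$ with $\mu\in\mathbb F_2$ and $\nu\in k_2/2$. Map $x_0$ to $2\in k_0$. Since $\widetilde P(2)=v_1\ne0$ mod $2$ [S, §6], we get $\mu=1$.

**Part (2).** There are two $\mathbb E_4$-$R$-algebra maps $R\otimes_kT(d)\to R$, induced by $g$ and by the augmentation. By Dunn additivity, the two-sided bar construction
$$R\otimes_{R\otimes_kT(d)}R\simeq R\otimes_{T(d)}k$$
is an $\mathbb E_3$-$R$-algebra. By Proposition 4.1(1), the $T(d)$-module $k$ is $\bigotimes_iT(d)/x_i$. So the underlying $R$-module is $\bigotimes_iR/x_i$. For a family of sequences, take the tensor product of these algebras.

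**Part (3).** Let $\eta\colon R\to A$ be an $\mathbb E_2$-realisation. Suppose $x_0,\dots,x_{i-1}\in I$, and put $\phi=g\iota$. For $n<p^i$, the element $c_n(\phi)=g(c_n(\iota))$ is a polynomial in $x_0,\dots,x_{i-1}$ without constant term. So it lies in $I$.

Let $n\le p^i$, and suppose inductively that $\eta\phi\simeq0$ in weights $<n$. Then $\eta\phi+\bar a\simeq0$ in weights $\le n$ for some $\bar a\in A_*$. Lift $\bar a$ to $a\in R_*$. Lemmas 3.1 and 3.2, applied to $\phi+a$, give
$$c_n(\phi)+\lambda_na\in I.$$
If $n<p^i$, torsion-freeness gives $\bar a=0$, and the induction continues. For $n=p^i$ we obtain $x_i\in I+(p^i)$.

**Part (4).** Suppose $I$ is closed. Extend each member of a regular generating sequence to an admissible sequence in $I$, and apply part (2). The result is $R/I$ tensored with modules $R/x$ for elements $x\in I$. These elements act as zero on $R/I$, since it is an $R$-ring [S, §4]. So the result is a sum of suspensions of $R/I$, and the unit generates one summand.

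Conversely, let $B$ be an $\mathbb E_3$-algebra as in the statement, and suppose $x_0,\dots,x_{i-1}\in I$. Let $\phi$ be the composite of $g\iota$ with $R\langle d\rangle\to B\langle d\rangle$. Now Lemma 3.1 applies directly in $B$: if $\phi$ is trivial below weight $n$, then $\phi=0+a$ in weights $\le n$, and $c_n(\phi)=\lambda_na$. The induction of part (3) gives $x_i\in p^i\pi_*B$. Since $1$ belongs to a basis, $x_i\in I+(p^i)$. ∎

## 6. Polynomial quotients of $MU$

By a *generator* of $k_*$ we mean an element of positive degree that generates the indecomposables in its degree.

**Lemma 6.1.** *If an admissible sequence in $k_*$ begins with a generator, then all its terms are generators.*

*Proof.* Let $B=k\otimes_{T(d)}k$ be the algebra of Theorem A(2). Since $d>0$, truncation gives an $\mathbb E_3$-map $B\to Z$, and there is only one $\mathbb E_4$-$Z$-algebra map $\bar T(d)\to Z$. We obtain an $\mathbb E_3$-map
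$$\operatorname{Bar}\bar T(d)=Z\otimes_kB\longrightarrow Z\otimes_kZ.$$
It sends the suspension of the universal class $x_i$ to $\pm\sigma g(x_i)$, because both are carried by the top cell of $Z\otimes_kk/g(x_i)$.

One more bar construction gives a ring map $H\to\pi_*THH(Z/k)$ sending $\mathrm{gh}_i$ to a unit multiple of $\sigma^2g(x_i)$. So, up to a unit,
$$\sigma^2g(x_i)\equiv(\sigma^2g(x_0))^{p^i}\pmod p.$$
The bar spectral sequences for $Z\otimes_kZ$ and $THH(Z/k)$ collapse. They show that an element $z$ of positive degree is a generator exactly when $\sigma^2z\not\equiv0$ mod $p$. Finally, $\pi_*THH(Z/k)$ is a polynomial $Z$-algebra [HW2, Theorem 2.5.4, case $n=0$], so it is reduced mod $p$. ∎

**Equivalence of (a), (b) and (c).** Clearly (b) implies (a), and (a) implies (c) by Theorem A(3).

Assume (c). Let $\mathcal N$ be the set of $N\ge2$ such that $I$ contains a generator of degree $2N-2$. The map on indecomposables induced by $k_*\to A_*$ is a surjection of free modules. So $\mathcal N$ indexes exactly the even degrees in which $A_*$ has no indecomposable. By comparison of ranks, any choice of generators in $I$, one for each $N\in\mathcal N$, generates $I$.

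By Lemmas 5.1 and 6.1, $\mathcal N$ is stable under multiplication by $p$. It is therefore a disjoint union of progressions $\{N,pN,p^2N,\dots\}$. For each progression choose an admissible sequence of generators in $I$. Together these form a regular sequence generating $I$, and Theorem A(2) gives (b).

Realisations can be localised. Conversely, suppose $W^{-1}A_*$ is $\mathbb E_2$-realisable, where $W\subset k_*$ is a multiplicative set disjoint from $I+(p)$. The realisation is an algebra over $W^{-1}k$, so $W^{-1}I$ is closed. The maps $A_*/p^i\to W^{-1}A_*/p^i$ are injective, so $I$ is closed. ∎

## 7. Dwork congruences

Let $\hat k=L_{K(1)}k$. For a $k$-module $M$ with torsion-free homotopy, $\pi_*L_{K(1)}M=(v_1^{-1}\pi_*M)^\wedge_p$. Let $L=\pi_0L_{K(1)}MUP$, the $p$-completion of $\bigoplus_d\hat k_d$.

We use three facts about the natural ring operation $\psi(x)=x^p+p\theta(x)$ on $K(1)$-local $\mathbb E_\infty$-rings with torsion-free homotopy.

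* On $L[[t]]=(L_{K(1)}MUP)^0(\mathbb{CP}^\infty)$ we have $\psi(t)=h(t)$, by the formula for the power operation on an Euler class [Q, An]. So $\psi$ agrees with the map defined in §1.
* The free $K(1)$-local $\mathbb E_\infty$-$\hat k$-algebra on a class $x$ of degree zero has homotopy $\hat k_*[x,\theta x,\theta^2x,\dots]$, weight by weight (McClure; see [Ho]).
* There is a map of spectra $\ell\colon gl_1R\to R$ that induces $U\mapsto\frac1p\log(U^p/\psi U)$ on the units in the degree-zero cohomology of a finite complex [R, Theorem 1.9]. By passage to the limit, this also holds for $\mathbb{CP}^\infty$ when $R$ is even.

Let $N_i$ and $\operatorname{Tr}_i$ be the norm and trace of functions on the finite flat group $F[p^i]$. Define $w_i\in\pi_0(\hat k\otimes_kT_{p^i})$ to be the weight $p^i$ component of $N_i(U_\iota)$. Thus $w_0=x_0$.

**Proposition 7.1.**

1. *Let $S$ be a graded $\mathbb E_\infty$-$\hat k$-algebra that is finite, free and even in each weight. Every graded $\mathbb E_4$-$k$-algebra map $g\colon T\to S$ satisfies $g(w_i)\equiv\psi g(w_{i-1})$ mod $p^{2i}$ for $i\geq1$.*
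2. *We have $w_i\equiv p^i\epsilon_ix_i$ mod $(x_0,\dots,x_{i-1})$, where $\epsilon_i\in\hat k_*$ is a unit.*

*Proof.* (1) We may extend scalars to $L_{K(1)}MUP$, since this is split injective on each homotopy group. Put $U=U_{g\iota}$. Logarithms below are computed weight by weight, after inverting $p$.

Since $\ell$ is an infinite loop map, it commutes with the construction $\partial$ of §3. In additive cohomology, $\partial$ sends $\xi(t)$ to the coefficient of $v$ in $\xi(t+_Fv)$. This coefficient is $D\xi$, where $D$ is the invariant derivation. So for some integral series $\xi$,
$$\log U-\tfrac1p\psi\log U=D\xi.\tag{3}$$

We claim that $\operatorname{Tr}_i(D\xi)\equiv0$ mod $p^{2i}$ for every $\xi\in L[[t]]$. This may be checked after a faithfully flat extension of $L/p^{2i}$ over which $F$ becomes the multiplicative group. There $D$ is a unit multiple of $z\,d/dz$. By continuity it suffices to treat $\xi=z^j$. The sum $\sum_{\zeta^{p^i}=1}j\zeta^j$ is zero unless $p^i\mid j$, in which case it is $p^ij$. This proves the claim.

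The isogeny $h$ maps $F[p^i]$ onto $(\psi F)[p^{i-1}]$ with degree $p$. Therefore $\operatorname{Tr}_i\psi=p\,\psi\operatorname{Tr}_{i-1}$. Taking traces in (3) gives
$$\log N_i(U)-\psi\log N_{i-1}(U)\equiv0\pmod{p^{2i}}.$$
Exponentiating gives $N_i(U)\equiv\psi N_{i-1}(U)$ mod $p^{2i}$. The operation $\psi$ multiplies weights by $p$, so the weight $p^i$ component is the required congruence.

(2) For weight reasons, $w_i\equiv b_ix_i$ mod $(x_0,\dots,x_{i-1})$ for some $b_i\in\hat k_*$. By Lemma 5.1 there is a map $T\to\hat k\langle0\rangle$ that kills $x_0,\dots,x_{i-1}$ and sends $x_i$ to $p^iv_1^{(p^i-1)/(p-1)}$. Part (1) then shows that $b_i=p^i\epsilon_i$ for some $\epsilon_i$.

Next map $T$ to the free algebra on $x$, with $g(x_0)=x$. Modulo decomposables, $g(w_i)=p^i\nu_i\theta^ix$, where $\nu_i\in\hat k_0$ is a multiple of $\epsilon_i$ and $\nu_0=1$. Also $\psi(\theta^{i-1}x)\equiv p\theta^ix$ modulo decomposables. Part (1) gives $\nu_i\equiv\psi\nu_{i-1}$ mod $p^i$. So $\nu_i\equiv1$ mod $p$, and $\epsilon_i$ is a unit. ∎

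**Lemma 7.2.** *Let $\hat I$ be as in Theorem B.*

1. *Dwork sequences form a graded ring under termwise operations, and a sequence of units is invertible in it. The ring is stable under $\delta(w)_j=(w_{j+1}-w_j^p)/p$, and $\delta$ preserves sequences in $\hat I$.*
2. *Condition (d) holds if the initial terms of the Dwork sequences in $\hat I$ generate $\hat I$ modulo $p$.*
3. *If (d) holds and $w$ is a Dwork sequence with $w_0,\dots,w_{i-1}\in\hat I$, then $w_i\in\hat I+(p^{2i})$.*

*Proof.* (1) Only stability under $\delta$ needs comment. The terms are integral because $\psi$ lifts Frobenius. They satisfy the congruences because $w_{j+1}\equiv\psi w_j$ mod $p^{2j+2}$ and $w_j^p\equiv\psi(w_{j-1})^p$ mod $p^{2j+1}$. They stay in $\hat I$ because $\hat A_*$ is torsion-free.

(2) The initial terms form an ideal, since $(\psi^jr)_j$ is a Dwork sequence for every $r$. So every element of $\hat I$ is a sum $\sum_mp^mb_m$ with each $b_m$ an initial term. Form the corresponding sum of sequences.

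(3) Suppose $w_0=\dots=w_{j-1}=0$ with $j<i$. Then $w_j=p^{2j}b_0$ with $b_0\in\hat I$. Extend $b_0$ to a Dwork sequence $b$ in $\hat I$, and subtract from $w$ the Dwork sequence $(0,\dots,0,p^{2j}b_0,p^{2j}b_1,\dots)$. Repeating this, we reduce to $w_0=\dots=w_{i-1}=0$, and then $p^{2i}\mid w_i$. ∎

**End of the proof of Theorem B.** Assume (a), with realisation $A$. Then $L_{K(1)}A$ realises $\hat A_*$ over $\hat k$, so $\hat I$ is closed by Theorem A(3). Each element of $\hat I$ thus begins an admissible sequence in $\hat I$. By Proposition 7.1, the associated elements $g(w_i)$ form a Dwork sequence in $\hat I$. This is (d).

Assume (d), and take an admissible sequence in $k_*$ with $x_0,\dots,x_{i-1}\in I$. Proposition 7.1 and Lemma 7.2(3) give $p^ix_i\in\hat I+(p^{2i})$. So $x_i$ vanishes in $\hat A_*/p^i$. Since $v_1\neq0$ in the domain $A_*/p$, the map $A_*/p^i\to\hat A_*/p^i$ is injective. This proves (c). ∎

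## 8. Applications

The following congruence supplies explicit Dwork sequences. It is a universal version of the kind of supercongruence proved by Coster and Van Hamme [CV] for elliptic curves with complex multiplication.

**Lemma 8.1.** *There is a unit $u\in L$ such that $a_{pN}\equiv u\,\psi(a_N)$ mod $(pN)^2$ for all $N\ge1$.*

*Proof.* The invariant differential of $F$ is $\omega=\sum a_Nt^{N-1}dt$. We take residues in $\mathcal L=L((t))^\wedge_p$. When needed, we pass to the finite free extension $L[[z]]/([p](z)/z)$, over which the points $c=[j](z)$ of $F[p]$ are defined.

Translation by $c$ preserves residues, and pullback along $h$ multiplies them by $p$. Indeed, $t^jdt$ is rationally exact for $j\ne-1$. For $dt/t$, use that $(t+_Fc)/t$ and $h/t^p$ differ from $1$ by topologically nilpotent elements.

We have $h^*(\psi\omega)=h'(0)\omega$, and $u=p/h'(0)$ is a unit by Weierstrass preparation. Hence
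$$u\,\psi(a_N)=\operatorname{Res}(h^{-N}\omega),\qquad a_{pN}=\operatorname{Res}(t^{-pN}\omega).$$

Let $p$ be odd, and write $h/t^p=\exp(pe)$ with $e\in\mathcal L$. Then
$$t^{-pN}\equiv h^{-N}(1+pNe)\pmod{(pN)^2}.$$
The sum of the translates of $e$ by $F[p]$ is $p^{-1}\log(h^p/h^p)=0$. Since $h$ and $\omega$ are translation invariant, $\operatorname{Res}(h^{-N}e\,\omega)=0$. The congruence follows.

Let $p=2$, and write $h=tt'$ with $t'=t+_Fc$. Since $t'/t\equiv1$ mod $2$, we have $t'^{-N}-t^{-N}=2Ne$ for some $e\in\mathcal L$. Translation invariance gives $\operatorname{Res}(e\omega)=0$. Squaring and taking residues gives
$$a_{2N}-u\psi(a_N)=2N^2\operatorname{Res}(e^2\omega).$$
In particular $a_{2j}\equiv ua_j^2$ mod $2$ for all $j$. Expanding $e$ in powers of $t$, we deduce $\operatorname{Res}(e^2\omega)\equiv u\operatorname{Res}(e\omega)^2=0$ mod $2$. ∎

It follows that each $a_{p^i}$ is a unit in $\hat k_*$, and that for every $n$,
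$$\alpha^{(n)}=(a_{np^i}/a_{p^i})_{i\ge0}$$
is a Dwork sequence.

Choose generators $z_N\in k_{2N-2}$, taking $z_{p^j}=v_j$ to be the Hazewinkel generators. These are defined by
$$a_{p^m}=\sum_{j=1}^mp^{j-1}a_{p^{m-j}}v_j^{p^{m-j}}.\tag{4}$$
By Milnor's criterion, up to units and decomposables, $a_N$ equals $(N/p)z_N$ if $N$ is a power of $p$, and $Nz_N$ otherwise.

**Proof of Corollary C.** Quillen's map kills $a_N$ unless $N$ is a power of $p$. So for $n>1$ prime to $p$, all the sequences $\delta^i\alpha^{(n)}$ lie in $\hat I$.

The initial term of $\delta^i\alpha^{(n)}$ is $p^{-i}\alpha^{(n)}_i$ plus a rational polynomial in the earlier terms of $\alpha^{(n)}$. It is therefore a unit multiple of $z_{np^i}$ plus an element of $\hat k_*$ involving only generators of lower degree. Modulo $p$, the latter is a polynomial in $v_1^{\pm1}$ and those generators.

By this triangularity, the quotient of $\hat k_*/p$ by these initial terms is $\mathbb F_p[v_1^{\pm1},v_2,\dots]$. So they generate $\hat I$ modulo $p$. Apply Lemma 7.2(2) and Theorem B. ∎

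**Proof of Corollary D.** For realisation over $k$, let $q\colon k_*\to BP_*$ be Quillen's map. For realisation over $BP$, let $q$ be induced by an $\mathbb E_4$-retraction $BP\to k\to BP$ [BM2]. Restricting along these two maps shows that, for $m\le3$, a form $f$ is $\mathbb E_m$-realisable over $BP$ exactly when $fq$ is $\mathbb E_m$-realisable over $k$.

In both cases, then, $\mathbb E_2$- and $\mathbb E_3$-realisability are equivalent to closedness of $\ker(fq)$. Each closedness condition involves a finite range of degrees, which gives (3).

In both cases $\ker q$ is closed, by Corollary C or because $k\to BP$ is an $\mathbb E_4$-map. So $\ker q$ is generated by admissible sequences of generators, as in §6. Adjoin any admissible sequence $(x_j)$ beginning with a generator of degree $|v_{n+1}|$. By Lemma 6.1, $x_j$ is a generator of degree $|v_{n+1+j}|$. The resulting ideal is $\ker(fq)$ for a form $f$, which is realisable by Theorem A(2). This proves (1). By Lemma 5.1, every realisable form arises in this way.

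Now suppose $f'$ agrees with $f$ on $v_j$ for $j\le n+i$. Then $f'q$ kills $x_0,\dots,x_{i-1}$, and $f'q(x_i)$ is a fixed unit times $(f'-f)(v_{n+1+i})$. If $f'$ is realisable, closedness makes this divisible by $p^i$. Conversely, Lemma 5.1 lets us add $p^ia$ to $x_i$ for any decomposable $a$. This produces every difference divisible by $p^i$, and proves (2). ∎

**Proof of Corollary E.** (1) Put $r=\alpha^{(p)}$. Then $\tau=\delta(r)/r^p$ is a Dwork sequence of degree zero, and $\rho_i=1+pf(\tau_i)$. So the stated congruences say that the constants $f(\tau_i)$ form a Dwork sequence.

Suppose they do. Then $\tau-f(\tau)$ is a Dwork sequence in $\hat I$. By (4), the initial term of $\delta^i(\tau-f(\tau))$ is a unit multiple of $v_{i+2}$ plus terms in lower generators. Together with the elements used for Corollary C, these generate $\hat I$ modulo $p$. So $f$ is realisable.

Conversely, suppose $f$ is realisable and the congruences hold below $i$. Subtract from $\tau$ the Dwork sequence $(f\tau_0,\dots,f\tau_{i-1},f\tau_{i-1},\dots)$. Lemma 7.2(3) gives $f\tau_i\equiv f\tau_{i-1}$ mod $p^{2i}$.

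(2) Set $v_1=1$ and $b_m=f(a_{2^m})$. For the Araki form, Araki's recursion gives $b_0=b_1=1$ and $b_m=b_{m-1}/(1-2^{2^m-1})$ for $m\geq2$. Therefore
$$\rho_1=-\tfrac{49}{127}\equiv17,\qquad\rho_2=\tfrac{127^2}{1-2^{15}}\equiv1\pmod{32},$$
so the form is not realisable.

On the other hand, $2^{m+1}$ divides $b_m-b_{m-1}$ for $m\ge2$. So (4) gives $4\mid f(v_m)$ by induction. Thus the ideal agrees modulo $4$ with that of the Hazewinkel form. The latter has all $\rho_i=1$, so its ideal is closed. Since $\widetilde P(x)$ depends only on $x$ mod $4$ [S, §5], the Araki form satisfies Strickland's condition.

(3) Apply $u\psi$ to (4), use Lemma 8.1, and subtract (4) for $m+1$. This gives
$$p^mv_{m+1}\equiv\sum_{j=1}^mp^{j-1}a_{p^{m+1-j}}\bigl(\psi(v_j)^{p^{m-j}}-v_j^{p^{m+1-j}}\bigr)\pmod{p^{m+1}}.$$
For odd $p$, the binomial theorem turns this into
$$v_{m+1}\equiv\sum_{j=1}^ma_{p^{m+1-j}}\,v_j^{p^{m+1-j}-p}\,\theta(v_j)\pmod p.$$
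Specialise to $\mathbb F_p[v]$ by $v_1\mapsto1$, $v_2\mapsto v$, and $v_j\mapsto0$ for $j>2$. This map factors through $\hat A_*/p$, and it sends each $a_{p^j}$ to $1$. We find successively
$$\theta(v_1)\mapsto v,\qquad\theta(v_2)\mapsto-v,\qquad\theta(v_m)\mapsto v^{p^{m-1}-p+1}-v\ne0\quad(m\ge3).$$
Condition (d) for $w_0=v_{n+1}$ would require $\theta(v_{n+1})\in\hat I+(p)$, so it fails. The statement for $E(n)$ follows from the localisation clause of Theorem B. ∎
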